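\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\SO}{\mathrm{SO}(n)}
\newcommand{\g}{\mathfrak g}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathsf K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ptr}{ptr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\polylog}{polylog}

\title{\textbf{The Spectrum of Kac's Walk Mixes in Nearly Linear Time}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
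Kac's walk on $\SO$ needs order $n^2$ steps to approach the Haar measure. Vaikuntanathan and Zamir conjectured that no efficient algorithm can see the difference after only $n\polylog(n)$ steps. Pillai, Smith and Vaikuntanathan proved this for low-degree polynomials of the entries, and asked whether the eigenvalues could serve as a distinguisher.

We show that they cannot, even for a computationally unbounded observer who knows all of them exactly. From any starting matrix, after $O(n\log^8 n)$ steps, the joint law of all $n$ eigenvalues is within $e^{-c\log^2 n}$ of its Haar counterpart in \emph{total variation}. The number of steps is optimal up to the power of the logarithm. The best earlier bound was $O(n^2)$, inherited from the mixing of the whole matrix.

The spectrum is not a Markov chain. We replace the Markov property by an exact integration-by-parts identity for functions of the spectrum. The coefficients of its error term are polynomials of degree less than $n$, and they can be reduced by a constant factor every $n\polylog(n)$ steps.
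\end{abstract}

\section{Introduction}

Kac's walk on $\SO$, proposed by Hastings~\cite{Has70} as a way to sample random rotations, is the Markov chain
\[
X_t=R_{i_tj_t}(\theta_t)\,X_{t-1}.
\]
Here $R_{ij}(\theta)$ rotates the $(i,j)$ coordinate plane through the angle $\theta$. The pairs $i_t\ne j_t$ and the angles $\theta_t\in[0,2\pi)$ are independent and uniform. The stationary law is the Haar measure $\mu$.

\paragraph{Previous Work on Mixing Times.}
The relaxation time of the walk is of order $n$ \cite{CCL03,Mas03}. A single column mixes in order $n\log n$ steps \cite{PS17}, with cutoff from a coordinate vector \cite{JM26}. The whole matrix is much slower, since its law is singular until time $\binom n2$. Oliveira~\cite{Oli09} proved a Wasserstein bound of $O(n^2\log n)$, and Pillai and Smith~\cite{PS26} obtained the same bound in total variation. A recent preprint of Jiang~\cite{Jia26} removes the logarithm.

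\paragraph{Pseudo-Mixing and the Spectrum.}
A product of $T$ plane rotations can be applied to a vector in time $O(T)$, so the regime of interest for algorithms is $T\ll n^2$. Vaikuntanathan and Zamir~\cite{VZ} conjectured that $X_T$ is computationally indistinguishable from a Haar matrix when $T=n\polylog(n)$. An unconditional proof is out of reach, and so one studies natural classes of tests. Pillai, Smith and Vaikuntanathan~\cite{PSV26} showed that $k$ columns mix in Wasserstein distance in $\tilde O(nk)$ steps, and that polynomials of degree $k$ are fooled after $\tilde O(nk^2)$ steps.

A natural next attack is to diagonalize the matrix. The authors of \cite{PSV26} ask whether low-degree polynomials of the spectrum can distinguish the two laws. They suggest that the spectrum, which consists of only $n$ numbers, should itself mix in $n\polylog(n)$ steps. They also identify the obstacle: unlike the columns, the eigenvalues do not form a Markov chain.

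\paragraph{Our Main Result.}
We prove this prediction in total variation.

\begin{theorem}[Informal]
Run Kac's walk for $O(n\log^8n)$ steps from any starting point. The result can be coupled with a Haar matrix so that, except with probability $n^{-\omega(1)}$, the two matrices have exactly the same eigenvalues.
\end{theorem}

The formal statement is Theorem~\ref{thm:main}. Some logarithm is necessary. If $X_0=I$ and $T\le(\frac12-\epsilon)n\log n$, then with high probability at least two coordinates are never chosen. In that case $1$ is a repeated eigenvalue, which has Haar probability zero.

\paragraph{Broader Perspective.}
Fooling low-degree polynomials does not by itself give such a theorem. A finitely supported measure can match all Haar moments up to any prescribed degree, and its spectrum is then at total variation distance one from the Haar spectrum. Our proof constructs polynomials whose smallness \emph{certifies} that every function of the spectrum has nearly the right mean. Low-degree information is used only to check this certificate.

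\subsection{Applications}

\paragraph{Spectral Distinguishers.}
Let $\nu,\nu'$ be the two spectral laws and let $\epsilon\le1/4$ be their total variation distance. For any square-integrable $f$, Cauchy--Schwarz applied to $\int(f-\nu'(f))\,d(\nu-\nu')$ gives
\[
|\nu(f)-\nu'(f)|^2\le8\epsilon\max(\Var_\nu f,\Var_{\nu'}f).
\]
So no function of the spectrum, of any degree, weakly distinguishes in the sense of \cite{PSV26}. Since the starting point is arbitrary, the observer may also multiply by fixed rotations on either side before diagonalizing.

\paragraph{Random Matrix Statistics.}
Every distributional limit theorem for the eigenvalues of a Haar rotation now holds for Kac's walk at time $O(n\log^8n)$. This includes sine-kernel statistics at each fixed bulk angle and the statistics near $\pm1$. Quantities that involve all the eigenvalues at fine resolution, such as extreme gaps or the maximum of the characteristic polynomial, also have asymptotically the same law in the two models.

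\subsection{Other Related Work}

For conjugation-invariant walks, such as those in \cite{Ros94,HJ17}, the conjugacy class is a Markov chain and character theory applies. Each step of these walks uses order $n$ random parameters. Killip and Nenciu~\cite{KN04} realize the Haar spectrum exactly with $O(n)$ parameters, using a special arrangement of $2\times2$ blocks with specially chosen laws. Bulk universality theorems \cite{EY17}, including the recent ones for sparse graphs \cite{BH26,HHW26}, describe local statistics and do not control the entire spectrum in total variation. For a parallel variant of Kac's walk, \cite{CLQ26} treats all moments on the symmetric subspace and \cite{CQS26} treats Stiefel manifolds.

Several of our tools come from earlier work. The transported directions $v_t$ of Section~\ref{sec:contr}, and the martingale structure of their covariance, are central to \cite{PS26}. Jiang~\cite{Jia26} works with divergence-free fields on the space of angles, and Lemma~\ref{lem:var} is a form of a Wick computation found there. We also use the PAC-Bayesian method with Gaussian shifts (see \cite{AC11}), exponential weights in the manner of Agmon~\cite{Agm82}, and a familiar way of upgrading Wasserstein bounds by integration by parts (see \cite{NP13}).

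\paragraph{Guide to the Paper.}
Section~\ref{sec:overview} states the theorem and outlines the argument. Section~\ref{sec:contr} constructs the certificate, and Section~\ref{sec:moments} gives the moment bound that checks it. Section~\ref{sec:proof} combines the two. The proofs of four lemmas are in the appendices.

\section{Technical Overview}\label{sec:overview}

\subsection{Notation and Standard Facts}

Let $G=\SO$. Its Lie algebra $\g$ has dimension $N=\binom n2$ and inner product $\ip AB=\Tr(A^\top B)$. Sums over $A$ or $B$ run over an orthonormal basis of $\g$. We write $|\cdot|$ for Euclidean and Hilbert--Schmidt norms, and $x\wedge y=xy^\top-yx^\top$, so that $R_{ij}(\theta)=\exp(\theta\,e_i\wedge e_j)$. For $f:G\to\R$ and $\xi:G\to\g$, put
\[
\partial_Af(x)=\tfrac{d}{ds}f(xe^{sA})\big|_{s=0},\quad
\nabla f=\sum_A(\partial_Af)A,\quad
\dv\xi=\sum_A\partial_A\ip A\xi,\quad \Delta=\dv\nabla .
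\]
A \emph{class function} is a function invariant under conjugation. A polynomial on $G$ is a polynomial in the matrix entries. The constants $c,C>0$ are universal and may change from line to line. We assume throughout that $n$ is large.

The eigenvalues of $x\in G$ are $e^{\pm i\lambda_a}$ with $0\le\lambda_1\le\dots\le\lambda_{\lfloor n/2\rfloor}\le\pi$, together with $1$ if $n$ is odd. The map $x\mapsto\lambda(x)$ is $1$-Lipschitz. We use the following known facts.

\begin{enumerate}
\item[(F1)] The walk has spectral gap $\frac{n+2}{2n(n-1)}$ on $L^2(G)$ \cite{CCL03,Mas03}. Its transition operator is an average of orthogonal projections. Hence one step $R$ satisfies $\|\E\rho(R)\|_\op\le1-\frac1{2n}$ in every unitary representation $\rho$ without invariant vectors.

\item[(F2)] The spectral gap of $-\Delta$ is $(n-1)/2$. The Ricci curvature of $G$ is $(n-2)/4\ge1$, so $\|\nabla e^{s\Delta}f\|_\infty\le e^{-s}\|\nabla f\|_\infty$ and $\|\nabla e^{s\Delta}f\|_\infty\le(2s)^{-1/2}\|f\|_\infty$ \cite{BGL14}. Each $\partial_A$ commutes with $\Delta$.

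\item[(F3)] Under $\mu$, the $\lambda_a$ form a determinantal process whose kernel is bounded by $Cn$. The number of them in $[0,\alpha]$ is distributed as a sum of independent Bernoulli variables, with mean $n\alpha/2\pi+O(\log n)$ and variance $O(\log n)$ \cite[Chapters 3--4]{Mec19}.

\item[(F4)] If $q\ge0$ is a polynomial of degree at most $D$ and $U$ is a random element of $G$, then
\[
\E q(U)\le\Big(1+\sum_\rho(\dim\rho)^2\|\E\rho(U)\|_\op\Big)\int q\,d\mu .
\]
The sum is over the distinct nontrivial irreducible representations in $\bigoplus_{d\le D}(\C^n)^{\otimes d}$. This is Fourier inversion together with $\|\hat q(\rho)\|_\op\le\int q\,d\mu$.

\item[(F5)] Let $(A_{kj})$ be a rectangular array of elements of $\g$. On vectors of polynomials of degree at most $d$, the block operator $(\partial_{A_{kj}})$ has $L^2(\mu)$ norm at most $d\,\|(A_{kj})\|_\op$. Indeed, these polynomials embed in a sum of tensor powers of $\C^n$ of order at most $d$, where $A$ acts as a sum of at most $d$ copies of itself.
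\end{enumerate}

\subsection{Statement of the Main Theorem}

\begin{theorem}\label{thm:main}
There are universal constants $c,C,n_0>0$ with the following property. Let $n\ge n_0$, let $L$ be an integer with $2\log n\le L\le n^{1/10}$, and let $H\sim\mu$. For every $X_0\in\SO$ and every $T\ge CnL^8$,
\[
\big\|\mathcal L(\lambda(X_T))-\mathcal L(\lambda(H))\big\|_{\mathrm{TV}}\le e^{-cL^2}.
\]
\end{theorem}

For the rest of the paper we fix such an $L$ and a large universal integer $C_0$, and set
\begin{equation}\label{eq:param}
r=L^2,\qquad b=C_0nL^6,\qquad M=\lfloor n/(10L^6)\rfloor .
\end{equation}

\subsection{Proof Sketch}

We want to show that $\E\Delta f(X_T)=\E\dv\nabla f(X_T)$ is tiny for every smooth class function $f$. There are two ways to change a vector field $\xi$ without changing $\E\dv\xi(X_T)$.

\begin{enumerate}
\item Integrating by parts in $b$ fresh angles replaces $\xi$ by $(I-\Sigma)\xi$, where $\Sigma$ is a random operator on $\g$ with mean $I$ and rank at most $b$. This multiplies the squared norm by about $N/b\gg1$, but it spreads the field over all $N$ directions.
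\item We may subtract any divergence-free field. We use fields tangent to the conjugacy classes, because these can be built without knowing $f$. The classes have codimension only $\lfloor n/2\rfloor$, and we manage to remove all but a fraction $\tilde O(n/N)$ of the squared norm.
\end{enumerate}

Together the two moves multiply the squared norm by $\tilde O(n/b)$. After $r$ rounds, $\nabla f$ has become $\cM_r\nabla f$, where $\cM_r$ does not depend on $f$ and is exponentially small in $L^2(\mu)$.

We need $\cM_r$ to be small at $X_T$, whose law is singular. We therefore carry out the second move with polynomials, so that $\cM_r$ has degree $n/\polylog(n)$. A final, independent stretch of the walk then transfers the $L^2(\mu)$ bound to $X_T$. This gives a superpolynomially small Wasserstein distance. The same construction shows that the map from angles to eigenvalues is nondegenerate, and total variation follows.

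\section{Contraction of Vector Fields}\label{sec:contr}

Divide the first $2rb$ steps into $r$ epochs of length $2b$, and let $I_j$ be the set of the last $b$ times in epoch $j$. Define unit vectors in $\g$, and operators on $\g$, by
\[
v_t=\tfrac1{\sqrt2}X_{t-1}^{-1}(e_{i_t}\wedge e_{j_t})X_{t-1},\qquad
\Sigma_jA=\frac Nb\sum_{t\in I_j}\ip{v_t}A\,v_t .
\]
This section proves the following theorem.

\begin{theorem}[The certificate]\label{thm:cert}
There are random polynomial maps $\cM_0=I,\cM_1,\dots,\cM_r$ from $G$ to $\mathrm{End}(\g)$, of degree at most $n/(2L^4)$ and determined by the first $2rb$ steps, with the following properties.
\begin{enumerate}
\item[(a)] Let $U\in G$ be independent of these steps, and let $X=UX_{2rb}$. For every smooth class function $f$,
\[
\E\Delta f(X)=\E\dv(\cM_r\nabla f)(X).
\]
\item[(b)] $\E\int|\cM_j|^2d\mu\le2Ne^{-2j}$ for $0\le j\le r$.
\item[(c)] If $y\in\g$ commutes with $x\in G$, then $\ip y{\cM_j(x)y}=\ip y{(I-\Sigma_j)\cM_{j-1}(x)y}$ for $1\le j\le r$.
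\end{enumerate}
\end{theorem}

\subsection{The Two Moves}

For $X$ as in (a) we have
\begin{equation}\label{eq:dX}
\partial X/\partial\theta_t=\sqrt2\,Xv_t .
\end{equation}
Let $\xi$ be a smooth field determined by the epochs before $j$. For $t\in I_j$, neither $\xi$ nor $v_t$ depends on the uniform angle $\theta_t$. Therefore
\begin{equation}\label{eq:move1}
\E\dv(\Sigma_j\xi)(X)=\frac N{b\sqrt2}\sum_{t\in I_j}\E\frac{\partial}{\partial\theta_t}\ip{v_t}{\xi(X)}=0 .
\end{equation}
This is the first move.

For the second move we treat the value of $\nabla f$ as a separate variable. Let $\mathcal F_k$ be the space of functions $u(x,y)$ on $G\times\g$ that are linear in $y$ and polynomial of degree at most $k$ in $x$. Simultaneous conjugation makes $\mathcal F_k$ a finite-dimensional representation of $G$, with generators
\[
D_Au(x,y)=\tfrac d{ds}u(e^{sA}xe^{-sA},e^{sA}ye^{-sA})\big|_{s=0}.
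\]
The Casimir operator $\mathcal C=\sum_AD_A^2$ is invertible on the sum of the nontrivial isotypic components, and this sum contains the range of every $D_A$. So for a $\g$-valued function $\Omega$ with coordinates in $\mathcal F_k$ we may define
\[
\dv_c\Omega=\sum_AD_A\ip A\Omega,\qquad
\cP\Omega=\sum_A\big(D_A\mathcal C^{-1}\dv_c\Omega\big)A .
\]
The coordinates of $\cP\Omega$ lie in $\mathcal F_k$, and $\dv_c\cP\Omega=\dv_c\Omega$.

The flow $x\mapsto e^{sA}xe^{-sA}$ preserves $\mu$, so its velocity field $\tau_xA=x^{-1}Ax-A$ is divergence-free. If $f$ is a class function, then $\nabla f(gxg^{-1})=g\nabla f(x)g^{-1}$. Write $u^f(x)=u(x,\nabla f(x))$. The last two observations give
\[
\dv(\tau\Omega^f)=\sum_A\partial_{\tau A}\ip A{\Omega^f}=(\dv_c\Omega)^f .
\]
Given a polynomial map $x\mapsto W_x\in\mathrm{End}(\g)$, define
\begin{equation}\label{eq:R}
\cR\zeta=(I-\tau W)\zeta+\tau\cP W\zeta .
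\end{equation}
Then $\zeta-\cR\zeta=\tau(I-\cP)W\zeta$, and so
\begin{equation}\label{eq:move2}
\dv(\cR\zeta)^f=\dv\zeta^f\qquad\text{for every smooth class function }f .
\end{equation}

\subsection{A Polynomial Approximate Inverse of $\tau$}

For $\cR$ to shrink a field, both $I-\tau W$ and $\dv_c(WA)$ should be small. A truncated Fourier series of $\tau^{-1}$ achieves the first goal. We achieve the second by antisymmetrizing it in three variables.

Fix a smooth function $\chi$ that equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. For nonzero $\mathbf k=(k,l,m)\in\mathbb Z^3$ with $k+l+m=0$, put
\[
\kappa(\mathbf k)=\sqrt2\,\chi\Big(\frac{|\mathbf k|}M\Big)\frac{(k-l)(l-m)(m-k)}{|\mathbf k|^3},
\]
and define
\begin{equation}\label{eq:W}
W_xA=-\frac A2+\frac1{2n}\sum_{\mathbf k}\kappa(\mathbf k)\,\Tr(x^m)\,x^kAx^l .
\end{equation}
Since $\kappa(-l,-k,-m)=\kappa(k,l,m)$, this operator preserves $\g$. Since $x^{-1}=x^\top$, it has degree at most $2M$ in $x$. It is equivariant: $W_{gxg^{-1}}(gAg^{-1})=g(W_xA)g^{-1}$.

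Choose an orthonormal eigenbasis $xu_a=e^{i\alpha_a}u_a$, $1\le a\le n$, that is closed under complex conjugation, and write $u_{\bar a}=\overline{u_a}$. Extend $W_x$ and $\tau_x$ to all complex matrices by the same formulas. Each $u_au_{a'}^*$ is an eigenvector of $W_x$ and of $I-\tau_xW_x$. Call the eigenvalues $w_{aa'}$ and $z_{aa'}$, respectively. Say that $x$ is \emph{regular} if every arc, of length $\ell$ say, contains $n\ell/2\pi$ of the $\alpha_a$ up to an error of at most $n/M$. By (F3), Bernstein's inequality and a union bound over $n$ grid points,
\begin{equation}\label{eq:irregular}
\mu(x\text{ is not regular})\le e^{-cL^6}.
\end{equation}

\begin{lemma}\label{lem:W}
For every $x$ we have $|w_{aa'}|=|w_{a'a}|\le n^2$ and $\sum_{a'}w_{aa'}=-n/2$. If $x$ is regular, then
\[
\sum_{a,a'}|z_{aa'}|^2\le\frac{Cn^2}M,\qquad
\max_a\sum_{a'}|w_{aa'}|\le Cn\log n,\qquad
\sum_a|w_{a\bar a}|^2\le CnM .
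\]
\end{lemma}

The proof is in Appendix~\ref{app:A}.

\subsection{One-Step Contraction}

In this subsection $v=g(e_1\wedge e_2)g^{-1}/\sqrt2$ with $g\sim\mu$, so that $\E\,N\ip vAv=A$. For a bilinear form $S$ on $\g$, define the partial trace $(\ptr S)_{ik}=\sum_jS(e_i\wedge e_j,e_k\wedge e_j)$. Its norm does not depend on the orthonormal basis $(e_i)$ of $\R^n$. The next lemma is also proved in Appendix~\ref{app:A}.

\begin{lemma}\label{lem:var}
$N^2\Var S(v,v)\le C(|S|^2+|\ptr S|^2)$. Also, $N^2\,\E\ip vA^2\ip vB^2\le C|A|^2|B|^2$.
\end{lemma}

Fix $(x_*,y_*)\in G\times\g$. We restrict functions to the orbit of this point and view them as functions of $g\in G$, through $(x,y)=(gx_*g^{-1},gy_*g^{-1})$. Let $\|\cdot\|_*$ be the resulting $L^2(\mu)$ norm, and call the degree in $g$ the \emph{orbit degree}. Restriction intertwines $\mathcal C$ with $\Delta$, so (F2) gives
\begin{equation}\label{eq:P}
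\|\cP\Omega\|_*^2\le\frac2{n-1}\|\dv_c\Omega\|_*^2 .
\end{equation}
By equivariance, each of $W$ and $\tau$ raises the orbit degree by at most $4$. The operator $\cP$ does not raise it.

\begin{lemma}\label{lem:step}
Let $\xi$ be $\g$-valued, with coordinates in some $\mathcal F_k$ and with orbit degree at most $d=10L^2$. If $x_*$ is regular, then
\[
\E\big\|\cR\big(\xi-N\ip v\xi v\big)\big\|_*^2\le CnL^6\|\xi\|_*^2 .
\]
For arbitrary $x_*$, the same bound holds with $n^C$ in place of $CnL^6$.
\end{lemma}

\begin{proof}
Let $x_*$ be regular, and put $\zeta=\xi-N\ip v\xi v$, which has mean zero. We bound the two terms of \eqref{eq:R}. Lemmas~\ref{lem:W} and~\ref{lem:var} give, pointwise on the orbit,
\begin{equation}\label{eq:term1}
\E|(I-\tau W)\zeta|^2\le N^2\,\E\ip v\xi^2|(I-\tau W)v|^2\le C|I-\tau W|^2|\xi|^2\le\frac{Cn^2}M|\xi|^2 .
\end{equation}
For the second term, the product rule gives $\dv_c(\ip v\xi Wv)=S_1(v,v)+S_2(v,v)$, where
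\[
S_1(A,B)=\ip A\xi\dv_c(WB),\qquad S_2(A,B)=\ip A{D_{WB}\xi}.
\]
By \eqref{eq:P}, Lemma~\ref{lem:var} and $\|\tau_x\|_\op\le2$,
\begin{equation}\label{eq:term2}
\E\|\tau\cP W\zeta\|_*^2\le\frac Cn\sum_{i=1}^2\big(\|S_i\|_*^2+\|\ptr S_i\|_*^2\big).
\end{equation}

\emph{The form $S_1$.} For constant $B$, equivariance gives $D_A(WB)=[A,WB]-W[A,B]$. Hence $\dv_c(WB)$ is the trace on $\g$ of the map $A\mapsto W[B,A]$. Compute it in the basis $u_a\wedge u_{a'}$, $a<a'$, of the complexification. There $W$ is diagonal with entries $w_{a\bar a'}=w_{a'\bar a}$, and $[B,\cdot\,]$ has diagonal entries $u_a^*Bu_a+u_{a'}^*Bu_{a'}$. Thus
\[
\dv_c(WB)=\sum_a\Big(\sum_{a'}w_{aa'}-w_{a\bar a}\Big)u_a^*Bu_a=-\sum_aw_{a\bar a}\,u_a^*Bu_a .
\]
The last step holds because the row sums of $w$ are constant and $\Tr B=0$. So $\dv_c(WB)=\ip\beta B$ for some $\beta\in\g$ with $|\beta|^2\le CnM$. Since $\ptr S_1=4\xi\beta^\top$, we get
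\[
|S_1|^2+|\ptr S_1|^2\le CnM|\xi|^2 .
\]

\emph{The norm of $S_2$.} Write $W_*=W_{x_*}$, and let $u_a$ now refer to $x_*$. At the point $g$, the derivative $D_{W(gBg^{-1})}$ is the derivative $\partial_{W_*B}$ in the variable $g$. By (F5),
\[
\|S_2\|_*^2=\sum_B\|\partial_{W_*B}\xi\|_*^2\le d^2\Big\|\sum_B(W_*B)^*(W_*B)\Big\|_\op\|\xi\|_*^2 .
\]
The positive matrix on the right can only increase if $B$ runs over an orthonormal basis of all complex matrices. It then does not depend on the basis, and it equals $\sum_{a,a'}|w_{aa'}|^2u_{a'}u_{a'}^*$. By Lemma~\ref{lem:W}, $\|S_2\|_*\le Cdn\log n\,\|\xi\|_*$.

\emph{The partial trace of $S_2$.} At the point $g$ we use the basis $(ge_i)$. Put $A_{kj}=W_*(e_k\wedge e_j)$ and $\eta_j(g)=\xi(g)ge_j$, and define a matrix $Q$ by $Qe_k=\sum_jA_{kj}e_j$. Then
\begin{equation}\label{eq:ptr}
|\ptr S_2|^2=4\sum_k\Big|\sum_j(\partial_{A_{kj}}\xi)ge_j\Big|^2=4\sum_k\Big|\sum_j\partial_{A_{kj}}\eta_j-\xi gQe_k\Big|^2 .
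\end{equation}
Expanding $W_*A=\sum_{a,a'}w_{aa'}u_au_a^*Au_{a'}u_{a'}^*$, we find
\begin{align*}
\sum_{k,j}e_ke_j^\top\otimes A_{kj}&=\sum_{a,a'}w_{aa'}\Big[(u_{\bar a}\otimes u_a)(u_{\bar a'}\otimes u_{a'})^*-(u_{\bar a'}\otimes u_a)(u_{\bar a}\otimes u_{a'})^*\Big],\\
Q&=\sum_a\Big(\sum_{a'}w_{aa'}-w_{a\bar a}\Big)u_au_a^* .
\end{align*}
The first operator is a copy of the matrix $(w_{aa'})$ minus a permutation matrix with weights $w_{aa'}$. By Lemma~\ref{lem:W} and Schur's test, both it and $Q$ have operator norm at most $Cn\log n$. The $\eta_j$ have degree at most $d+1$, and $\sum_j|\eta_j|^2=|\xi|^2$. Hence (F5) and \eqref{eq:ptr} give $\|\ptr S_2\|_*\le Cdn\log n\,\|\xi\|_*$.

Combining these bounds with \eqref{eq:term1} and \eqref{eq:term2} gives the factor $C(n^2/M+nd^2\log^2n)\le CnL^6$. For arbitrary $x_*$, repeat the argument using only $|w_{aa'}|\le n^2$ and $|z_{aa'}|\le1+2n^2$.
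\end{proof}

\subsection{Iterating Over Epochs}

\begin{proof}[Proof of Theorem~\ref{thm:cert}]
Set $\xi_0(x,y)=y$ and $\xi_j=\cR(I-\Sigma_j)\xi_{j-1}$, where $\Sigma_j$ is treated as a constant operator. Write $\xi_j(x,y)=\cM_j(x)y$. The degree in $x$ is at most $r(2M+2)\le n/(2L^4)$. The orbit degree is at most $2+8r\le10L^2$.

Part (a) follows by applying \eqref{eq:move1} and \eqref{eq:move2} for $j=1,\dots,r$. For (c), note that $\cR\zeta-\zeta$ takes values in the range of $\tau_x$. This range is orthogonal to every $y$ that commutes with $x$.

For (b), fix an orbit, condition on the first $j-1$ epochs, and write $\xi=\xi_{j-1}$. Given the steps before time $t$, the vector $v_t$ is, up to sign, uniform on an orthonormal basis of $\g$. So the functions $\cR(\xi-N\ip{v_t}\xi v_t)$, $t\in I_j$, are martingale differences, and
\[
\E\|\xi_j\|_*^2=\frac1{b^2}\sum_{t\in I_j}\E\big\|\cR(\xi-N\ip{v_t}\xi v_t)\big\|_*^2 .
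\]
For a fixed pair $(i_t,j_t)$, the squared norm on the right is a nonnegative polynomial of degree at most $8$ in $X_{t-1}$. At least $b$ steps of the epoch precede time $t$. By (F1) and (F4), the expectation is therefore at most twice its value for a Haar-distributed $X_{t-1}$.

Now apply Lemma~\ref{lem:step}, and choose $C_0$ in \eqref{eq:param} large. Each epoch multiplies $\E\|\xi_j\|_*^2$ by at most $e^{-2}$ if $x_*$ is regular, and by at most $n^C$ otherwise. Sum over $y_*$ in an orthonormal basis of $\g$ and integrate over $x_*\sim\mu$. By \eqref{eq:irregular},
\[
\E\int|\cM_j|^2d\mu\le N\big(e^{-2j}+n^{Cj}e^{-cL^6}\big)\le2Ne^{-2j}.\qedhere
\]
\end{proof}

\section{Bounds on Moments of Polynomials}\label{sec:moments}

Facts (F1) and (F4) handle polynomials of degree $D$ after $O(nD\log n)$ steps. Our certificate has nearly linear degree, so we need a better bound. We get it by discarding a rare event.

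\begin{theorem}\label{thm:moments}
For some $T'\le CnL^8$, the product $U$ of $T'$ steps of the walk has the following property. There is an event $\mathcal G$, determined by these steps, such that $\PP(\mathcal G)\ge1-e^{-L^2/2}$ and
\[
\E[q(U)\mid\mathcal G]\le2\int q\,d\mu
\]
for every nonnegative polynomial $q$ of degree at most $n/L^4$.
\end{theorem}

View a tensor $\psi\in(\C^n)^{\otimes d}$ as a function of a configuration $\mathbf c\in[n]^d$ of $d$ particles on $n$ sites. Let $\mathbf c^{pp'\to j}$ be the result of moving particles $p$ and $p'$ to site $j$. The space $\cH_d$ of \emph{traceless} tensors is defined by
\[
\sum_{j=1}^n\psi(\mathbf c^{pp'\to j})=0\qquad\text{for all }\mathbf c\text{ and all }p\ne p' .
\]
It is $G$-invariant, and its orthogonal complement is spanned by copies of $(\C^n)^{\otimes(d-2)}$. So every representation in (F4) occurs in some $\cH_d$ with $1\le d\le D$. For $1\le d<n$, the invariant tensors are spanned by pairings, so $\cH_d$ contains none.

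Call a site \emph{light} if it holds between $1$ and $L$ particles. Let $\ell(\mathbf c)$ be the number of light sites, and let $\mathsf Q$ be the projection onto configurations with $\ell\le d/(4L)$. Let $\K=\E R^{\otimes d}$, where $R$ is one step. The first lemma below says that averaging removes everything except tensors whose particles are crowded onto few sites. The second will imply that a typical product of rotations disperses such a crowd. They are proved in Appendices~\ref{app:B} and~\ref{app:C}.

\begin{lemma}\label{lem:crowd}
Let $1\le d\le n/L^4$. Every unit vector $\psi\in\cH_d$ satisfies
$|(I-\mathsf Q)\K^{nL^3}\psi|\le2e^{-d/(16L^4)}$.
\end{lemma}

\begin{lemma}\label{lem:spread}
For some $T_1\le CnL^3$, the product $P$ of $2T_1$ steps satisfies the following with probability at least $1-2e^{-L^2}$. Every submatrix of $P$ with at most $n/L^5$ rows and at most $n/L^5$ columns has operator norm at most $\delta=10^{-4}$.
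\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:moments}]
Let $P$ be as in the conclusion of Lemma~\ref{lem:spread}, and let $1\le d\le n/L^4$. Classify the configurations selected by $\mathsf Q$ according to two sets: the set $S$ of sites holding more than $L$ particles, and the set $J$ of particles on those sites. Then $|S|\le d/L$ and $|J|\ge3d/4$. There are at most $(n+1)^{d/L}2^d\le(2e)^d$ classes. The block of $P^{\otimes d}$ between classes $(S,J)$ and $(S',J')$ has norm at most $\delta^{|J\cap J'|}\le\delta^{d/2}$. Therefore
\[
\|\mathsf QP^{\otimes d}\mathsf Q\|_\op\le(4e^2\sqrt\delta)^d\le e^{-d}.
\]
Since $\K$ is self-adjoint, Lemma~\ref{lem:crowd} now shows that $\K^{nL^3}P^{\otimes d}\K^{nL^3}$ has norm at most $5e^{-d/(16L^4)}$ on $\cH_d$. By (F1), this norm is also at most $1/5$. Taking the geometric mean, it is at most $e^{-d/(32L^4)}$.

Let $U$ consist of $64L^5$ segments, each made of three stretches of lengths $nL^3$, $2T_1$ and $nL^3$. Let $\mathcal G$ be the event that every middle stretch satisfies the conclusion of Lemma~\ref{lem:spread}. It fails with probability at most $128L^5e^{-L^2}\le e^{-L^2/2}$. Condition on the middle stretches and average over the others. This shows that $\E[U^{\otimes d}\mid\mathcal G]$ has norm at most $e^{-2Ld}\le n^{-4d}$ on $\cH_d$. The sum in (F4) is then at most $\sum_{d\ge1}n^{2d}n^{-4d}\le1$.
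\end{proof}

\section{Proof of the Main Theorem (Theorem~\ref{thm:main})}\label{sec:proof}

Our bound will be uniform in $X_0$, so by the Markov property it suffices to take $T=2rb+T'\le CnL^8$. Write $X=X_T=UX_{2rb}$. We condition throughout on the event $\mathcal G$ of Theorem~\ref{thm:moments}. This costs $e^{-L^2/2}$ in total variation. It does not affect the law of the first $2rb$ steps or their independence from $U$.

If $p$ is a polynomial of degree at most $n/(2L^4)$ determined by the first $2rb$ steps, then conditioning on these steps gives
\begin{equation}\label{eq:transfer}
\E\,p(X)^2\le2\,\E\int p^2d\mu .
\end{equation}

\paragraph{Step 1: Lipschitz tests.}
Let $f$ be a smooth class function with $|\nabla f|\le1$, and put $f_s=e^{s\Delta}f$. For unit vectors $A,B$, (F2) gives
\[
|\partial_Bf_s|\le e^{-s},\qquad|\partial_A\partial_Bf_s|=|\partial_Ae^{s\Delta/2}\partial_Bf_{s/2}|\le s^{-1/2}e^{-s/2}.
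\]
Let $m_{AB}$ be the entries of $\cM_r$. By Theorem~\ref{thm:cert}(a),
\[
\int f\,d\mu-\E f(X)=\int_0^\infty\E\Delta f_s(X)\,ds=\int_0^\infty\sum_{A,B}\E\big[m_{AB}\,\partial_A\partial_Bf_s+\partial_Am_{AB}\,\partial_Bf_s\big](X)\,ds .
\]
By \eqref{eq:transfer}, Theorem~\ref{thm:cert}(b) and (F5), both $m_{AB}(X)$ and $\partial_Am_{AB}(X)$ have second moment at most $n^Ce^{-2r}$. Hence
\begin{equation}\label{eq:wass}
|\E f(X)-\E f(H)|\le\eta:=n^Ce^{-r}.
\end{equation}
Smoothing with the heat semigroup extends \eqref{eq:wass} to all $1$-Lipschitz class functions.

\paragraph{Step 2: Nondegeneracy.}
Let $0<\epsilon<1$, and let $\mathrm{gap}(x)$ be the least distance between two of the $n$ eigenvalues of $x$. This is a $2$-Lipschitz class function. The kernel bound in (F3) gives $\PP(\mathrm{gap}(H)\le3\epsilon)\le Cn^2\epsilon$. By \eqref{eq:wass},
\begin{equation}\label{eq:gap}
\PP(\mathrm{gap}(X)\le2\epsilon)\le Cn^2\epsilon+2\eta/\epsilon .
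\end{equation}
Where the spectrum is simple, $\lambda$ is smooth and $\nabla\lambda_a=y_a/\sqrt2$. Here the $y_a$ are the unit generators of rotation in the invariant planes of $X$. They are orthonormal and commute with $X$. By \eqref{eq:dX}, the Jacobian $\mathsf J$ of $\lambda(X)$ with respect to $(\theta_t)_{t\le2rb}$ has entries $\mathsf J_{at}=\ip{y_a}{v_t}$.

By \eqref{eq:transfer}, Theorem~\ref{thm:cert}(b) and Markov's inequality, the event
\begin{equation}\label{eq:good}
|\cM_r(X)|\le\tfrac12,\qquad\max_j|\cM_j(X)|\le1/\epsilon
\end{equation}
fails with probability at most $\eta+Cn^2\epsilon^2$. Suppose that it holds, and let $y$ be any unit vector in the span of the $y_a$. Summing Theorem~\ref{thm:cert}(c) over $j$ gives
\[
\tfrac12\le1-\ip y{\cM_r(X)y}=\sum_{j=1}^r\ip{\Sigma_jy}{\cM_{j-1}(X)y}\le\frac{rN}\epsilon\max_t|\ip{v_t}y| .
\]
So on the event \eqref{eq:good}, the smallest singular value satisfies $\sigma_{\min}(\mathsf J^\top)\ge2\epsilon/n^3$.

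\paragraph{Step 3: Regularity of the spectral law.}
Let $h(u)=\min(1,(u-1)_+)$, and define the cutoff
\[
\Xi=h\big(\mathrm{gap}(X)/\epsilon\big)\;h\big(n^3\sigma_{\min}(\mathsf J^\top)/\epsilon\big),
\]
with $\Xi=0$ if the spectrum is not simple. By Step 2, $\E(1-\Xi)\le Cn^2\epsilon+C\eta/\epsilon$.

Fix $U$ and the coordinate pairs. Where $\mathrm{gap}(X)\ge\epsilon$, perturbation theory for simple eigenvalues bounds the first and second derivatives of $\lambda(X)$ in the angles by $(n/\epsilon)^C$. Hence
\[
V_a=\Xi\,\mathsf J^\top(\mathsf J\mathsf J^\top)^{-1}e_a,
\]
extended by zero, is a vector field on the torus of angles with Lipschitz constant at most $(n/\epsilon)^C$. It satisfies $\mathsf JV_a=\Xi e_a$. For smooth $F:\R^{\lfloor n/2\rfloor}\to[-1,1]$, integration by parts on the torus gives
\begin{equation}\label{eq:BV}
\big|\E[\Xi\,\partial_aF(\lambda(X))]\big|=\big|\E[F(\lambda(X))\dv_\theta V_a]\big|\le(n/\epsilon)^C .
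\end{equation}
The same bound holds for $H$ with the cutoff $h(\mathrm{gap}(H)/\epsilon)$, by integrating by parts on $G$ along $\sqrt2\,y_a$.

\paragraph{Step 4: Conclusion.}
For $s>0$ let $F^s(\lambda)=\E F(\lambda+s\gamma)$, where $\gamma$ is a standard Gaussian vector. Then $F^s$ is $(1/s)$-Lipschitz. Applying \eqref{eq:BV} to translates of $F$ gives
\[
\big|\E[\Xi\,(F-F^s)(\lambda(X))]\big|\le ns(n/\epsilon)^C,
\]
and likewise for $H$. Applying \eqref{eq:wass} to $sF^s\circ\lambda$, we conclude that
\[
|\E F(\lambda(X))-\E F(\lambda(H))|\le Cn^2\epsilon+C\eta/\epsilon+s(n/\epsilon)^C+\eta/s .
\]
Take $s=e^{-r/2}$ and $\epsilon=e^{-c'r}$, with $c'$ a small universal constant. Since $r=L^2\ge4\log^2n$, the right side is at most $e^{-cL^2}$. Taking the supremum over $F$ completes the proof. \qed

\section{Open Questions}

\begin{itemize}
\item We have not optimized the exponent $8$. Does the spectrum mix in $O(n\log n)$ steps, and is there a cutoff?
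\item Does Theorem~\ref{thm:main} remain true, after $\tilde O(nk)$ steps, if the observer also sees $k$ coordinates of every eigenvector? Our method would need an analogue of \eqref{eq:W} for conjugation by $\mathrm{SO}(n-k)$.
\item The second move used the symmetry of the level sets of the spectrum. Which other statistics with $\tilde O(n)$ real parameters admit a low-degree certificate?
\end{itemize}

\appendix

\section{Kernel and Variance Calculations}\label{app:A}

\begin{proof}[Proof of Lemma~\ref{lem:W}]
Distances between angles are measured on the circle. Define
\[
\Theta(\alpha,\beta,\gamma)=-i\sum_{\mathbf k}\kappa(\mathbf k)e^{i(k\alpha+l\beta+m\gamma)},\qquad
\omega_{aa'}=\frac1n\sum_{a''}\Theta(\alpha_a,\alpha_{a'},\alpha_{a''}).
\]
Since $\kappa$ is odd and totally antisymmetric, $\Theta$ is real and totally antisymmetric. Put $u=\alpha_a-\alpha_{a'}\in[-\pi,\pi]$. The eigenvalue of $\tau_x$ on $u_au_{a'}^*$ is $e^{-iu}-1$, so \eqref{eq:W} gives
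\[
w_{aa'}=\tfrac12(-1+i\omega_{aa'}),\qquad|z_{aa'}|=\big|\cos\tfrac u2-\omega_{aa'}\sin\tfrac u2\big| .
\]
Antisymmetry of $\Theta$ in its last two variables gives $\sum_{a'}\omega_{aa'}=0$. Also $\omega_{a'a}=-\omega_{aa'}$ and $|\Theta|\le CM^2$. This proves the claims for general $x$.

Let $\chi_k=\chi(\sqrt2k/M)$. The average of $\Theta(\alpha_a,\alpha_{a'},\gamma)$ over $\gamma$ is $\omega_0(u)=2\sum_{k\ge1}\chi_k\sin ku$. Summation by parts gives
\[
\cos\tfrac u2-\omega_0(u)\sin\tfrac u2=\sum_{k\ge1}(\chi_k-\chi_{k+1})\cos\big((k+\tfrac12)u\big).
\]
A second summation by parts bounds this by $C/(1+M|u|)$. Together with $|\omega_0|\le CM$, it also gives $|\omega_0(u)|\le CM/(1+M|u|)$.

Next we compare $\omega_{aa'}$ with $\omega_0(u)$. Decompose $\chi$ dyadically, so that $\kappa(\mathbf k)=\sum_\nu\kappa_0(\mathbf k/\nu)$ with $\nu\in\{M,M/2,\dots\}\cap[1,\infty)$. Here $\kappa_0$ is a fixed smooth function supported on an annulus in the plane $k+l+m=0$. By Poisson summation, the corresponding piece $\Theta_\nu$ satisfies
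\[
|\partial_\gamma\Theta_\nu|\le C\nu^3\big(1+\nu|\alpha-\gamma|+\nu|\beta-\gamma|\big)^{-5}.
\]
Therefore
\[
\int|\partial_\gamma\Theta(\alpha_a,\alpha_{a'},\gamma)|\,d\gamma\le C\sum_\nu\frac{\nu^2}{(1+\nu|u|)^3}\le\frac{CM^2}{(1+M|u|)^2}.
\]
If $x$ is regular, the empirical measure of its eigenangles has discrepancy at most $1/M$. Integration by parts then gives $|\omega_{aa'}-\omega_0(u)|\le CM/(1+M|u|)^2$. Hence
\[
|w_{aa'}|\le\frac{CM}{1+M|u|},\qquad|z_{aa'}|\le\frac C{1+M|u|}.
\]
An arc of length $1/M$ contains at most $2n/M$ eigenangles, and the three bounds follow by summing over such arcs. For the last one, note that $|\alpha_a-\alpha_{\bar a}|$ is twice the distance from $\alpha_a$ to $\{0,\pi\}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:var}]
Subtract a multiple of the inner product from $S$ so that $\Tr S=0$. This centers $S(v,v)$. It replaces $S$ and $\ptr S$ by their traceless parts, so it increases neither norm.

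Let $p,q$ be independent standard Gaussian vectors in $\R^n$. By rotation invariance, $p\wedge q$ has the law of $\varrho v$, where $\varrho$ is independent of $v$ and $\E\varrho^4\ge(\E\varrho^2)^2\ge N^2$. It therefore suffices to bound the second moment of
\[
S(p\wedge q,p\wedge q)=\sum_{i,j,k,l}S(e_i\wedge e_j,e_k\wedge e_l)\,p_ip_kq_jq_l .
\]
Write $p_ip_k=\delta_{ik}+(p_ip_k-\delta_{ik})$, and do the same for $q_jq_l$. This gives four orthogonal terms. The constant term is $4\Tr S=0$. Two terms are centered Gaussian quadratic forms with matrix $\ptr S$, and each has second moment at most $2|\ptr S|^2$. The remaining term has second moment at most $C|S|^2$. This proves the first claim.

Taking $S=\ip\cdot A\ip\cdot A$, for which $\ptr S=4AA^\top$, gives $N^2\,\E\ip vA^4\le C|A|^4$. The second claim follows by Cauchy--Schwarz.
\end{proof}

\section{Proof of Lemma~\ref{lem:crowd}}\label{app:B}

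Let $\Pi_{ij}$ be the average of $R_{ij}(\theta)^{\otimes d}$ over $\theta$. It is an orthogonal projection, and $\K$ is the average of the $\Pi_{ij}$. Let $\mathsf L_{ij}$ be the generator of $R_{ij}(\theta)^{\otimes d}$. An \emph{$(i,j)$-block} is a set of configurations obtained by specifying which particles lie in $\{i,j\}$ and where all the others are. Both $\Pi_{ij}$ and $\mathsf L_{ij}$ act within blocks. On a block with $k$ particles in $\{i,j\}$ we have $\|\mathsf L_{ij}\|_\op\le k$. On any block, $\ell$ varies by at most $2$.

Put $\sigma=L^{-3}$ and $\phi=e^{\sigma\ell}$. For $\psi\in\cH_d$ and a function $F$ of the configuration, write
\[
\langle F\rangle_\psi=\sum_{\mathbf c}F(\mathbf c)|\psi(\mathbf c)|^2,\qquad
\mathcal E=\frac1{n(n-1)}\sum_{i\ne j}\langle\phi\rangle_{(I-\Pi_{ij})\psi}.
\]

\paragraph{Light sites cost energy.}
Let $n_j=n_j(\mathbf c)$ be the number of particles at $j$. If site $i$ is light and site $j$ is empty, then
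\[
(\mathsf L_{ij}^2\psi)(\mathbf c)=-n_i\psi(\mathbf c)+\sum_{p\ne p'\text{ at }i}\psi(\mathbf c^{pp'\to j}).
\]
Sum over the empty sites $j$, of which there are at least $n/2$. Because $\psi$ is traceless, the last sum becomes minus the corresponding sum over the occupied sites. Cauchy--Schwarz, with weights $n_j$ in that sum, gives
\[
\frac{n^2}8|\psi(\mathbf c)|^2\le n\sum_{j:\,n_j=0}|(\mathsf L_{ij}^2\psi)(\mathbf c)|^2+L^2d\sum_{p\ne p'\text{ at }i}\ \sum_{j:\,n_j>0}\frac{|\psi(\mathbf c^{pp'\to j})|^2}{n_j}.
\]
Multiply by $\phi(\mathbf c)$, and sum over $\mathbf c$ and its light sites $i$. Since $\mathsf L_{ij}^2=\mathsf L_{ij}^2(I-\Pi_{ij})$, the first term contributes at most $2n^3L^4\mathcal E$. In the second, put $\mathbf c'=\mathbf c^{pp'\to j}$. Then $n_j(\mathbf c)\ge n_j(\mathbf c')/3$ and $\phi(\mathbf c)\le2\phi(\mathbf c')$. Given $\mathbf c'$ and $j$, there are at most $n\cdot n_j(\mathbf c')^2$ choices of $(i,p,p')$. So the second term contributes at most $6L^2nd^2\langle\phi\rangle_\psi$. Thus
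\begin{equation}\label{eq:cost}
\langle\phi\ell\rangle_\psi\le16nL^4\mathcal E+\frac{48L^2d^2}n\langle\phi\rangle_\psi .
\end{equation}

\paragraph{Averaging dissipates energy.}
On a single $(i,j)$-block, write $\psi=\psi_1+\psi_2$ with $\psi_1=\Pi_{ij}\psi$, and let $\phi_0$ be the minimum of $\phi$. Since $\psi_1\perp\psi_2$ and $0\le\phi-\phi_0\le3\sigma\phi_0$,
\[
2|\ip{\psi_1}{\phi\psi_2}|\le6\sigma\phi_0|\psi_1||\psi_2|\le\tfrac12\langle\phi\rangle_{\psi_2}+18\sigma^2\langle\phi\rangle_\psi .
\]
Hence $\langle\phi\rangle_{\psi_1}\le(1+18\sigma^2)\langle\phi\rangle_\psi-\frac12\langle\phi\rangle_{\psi_2}$ on the block. The term $18\sigma^2$ is not needed if both sites are empty. For any configuration, this is so for all but a fraction $2d/n$ of the pairs. Summing over blocks and using convexity,
\begin{equation}\label{eq:diss}
\langle\phi\rangle_{\K\psi}\le\Big(1+\frac{36\sigma^2d}n\Big)\langle\phi\rangle_\psi-\frac{\mathcal E}2 .
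\end{equation}

\paragraph{Conclusion.}
Put $\ell_0=d/(16L)$ and $\gamma=\ell_0/(32nL^4)$. Since $d\le n/L^4$, we have $48L^2d^2/n+1152\sigma^2L^4d\le1200d/L^2\le\ell_0$. For $|\psi|\le1$, \eqref{eq:cost} and \eqref{eq:diss} therefore give
\[
\langle\phi\rangle_{\K\psi}\le\Big\langle\phi\cdot\Big(1-\frac{\ell-\ell_0}{32nL^4}\Big)\Big\rangle_\psi\le(1-\gamma)\langle\phi\rangle_\psi+2\gamma e^{2\sigma\ell_0}.
\]
In the last step we split according to whether $\ell\ge2\ell_0$. The operator $\K$ is a contraction of $\cH_d$, so we may iterate. Initially $\langle\phi\rangle_\psi\le e^{\sigma d}$, and $\gamma nL^3\ge\sigma d$. After $nL^3$ steps, $\langle\phi\rangle$ is at most $3e^{2\sigma\ell_0}$. On the range of $I-\mathsf Q$ we have $\phi\ge e^{4\sigma\ell_0}$, so
\[
|(I-\mathsf Q)\K^{nL^3}\psi|^2\le3e^{-2\sigma\ell_0}=3e^{-d/(8L^4)}.
\]
This proves the lemma. \qed

\section{Proof of Lemma~\ref{lem:spread}}\label{app:C}

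Let $P_t$ be the product of the first $t$ steps. Set $h=C_1L$ and $T_1=C_2nL^3$, where first $C_1$ and then the integer $C_2$ are chosen large. Call a unit vector \emph{spread} if its coordinates of modulus greater than $h\sqrt{2/n}$ have Euclidean norm at most $\delta/4$.

\paragraph{Every vector is spread at some time.}
We claim that, with probability at least $1-e^{-L^2}$, for every unit vector $x$ there is a time $t\le T_1$ at which $P_tx$ is spread.

Let the walk act on $L^2(\R^n)$ with the standard Gaussian measure. Let $\Pi_{ij}$ and $\K$ now denote the averaging operators on this space. For $z\in\R^n$, put $N_u(z)=\#\{i:|z_i|\ge u\}$ and $N^-(z)=\#\{j:|z_j|\le2\}$. Let $E=\{|z_i|\ge h,\ |z_j|\le2\}$ and $E'=\{z_i^2+z_j^2\ge h^2\}$. Then $\Pi_{ij}1_E\le(2/h)1_{E'}$, and $1_{E'}$ commutes with $\Pi_{ij}$. So for $f\in L^2$,
\[
\|1_Ef\|^2\le2\|(I-\Pi_{ij})f\|^2+2\|1_E\Pi_{ij}f\|^2\le2\ip f{(I-\Pi_{ij})f}+\frac4h\|1_{E'}f\|^2 .
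\]
Averaging over ordered pairs gives the operator inequality
\[
V:=\frac{N_hN^-}{2n^2}-\frac{4N_{h/2}}{hn}\ \le\ I-\K .
\]
Thus $0\le\K\le e^{-V}$, and so $\|\K^{1/2}e^V\K^{1/2}\|_\op\le1$. If $z$ is a standard Gaussian vector independent of the walk, it follows that
\[
\E\exp\sum_{t=1}^{T_1}V(P_tz)=\big\langle1,(\K^{1/2}e^V\K^{1/2})^{T_1}1\big\rangle\le1 .
\]
With probability at least $1-e^{-L^2}$, the expectation over $z$ alone is at most $e^{L^2}$. On this event, the Gibbs variational inequality for a shifted Gaussian gives
\begin{equation}\label{eq:pac}
\sum_{t=1}^{T_1}\E_zV(P_ty+z)\le\frac{|y|^2}2+L^2\qquad\text{simultaneously for all }y\in\R^n .
\end{equation}

Let $x$ be a unit vector, let $1\le m\le n/h^2$ be a power of two, and take $y=h\sqrt m\,x$. Let $k_t(m)$ be the number of coordinates of $P_tx$ whose square is at least $1/m$. The vector $P_ty+z$ has independent coordinates. Each of those counted by $k_t(m)$ has modulus at least $h$ with probability at least $1/2$. Since $|y|^2\le n$, Chebyshev's inequality gives $\E_zN^-\ge n/2$. Finally, $\E_zN_{h/2}\le16m+n\PP(|z_1|\ge h/4)\le17m$. Hence
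\[
\E_zV(P_ty+z)\ge\frac{k_t(m)}{16n}-\frac{68m}{hn}.
\]
The coordinates of $P_tx$ of modulus greater than $h\sqrt{2/n}$ have squared norm at most $\sum_m2k_t(m)/m$, and there are at most $L$ values of $m$. By \eqref{eq:pac}, the average of this squared norm over $t\le T_1$ is at most
\[
CL\Big(\frac1h+\frac{n(h^2+L^2)}{T_1}\Big)\le(\delta/4)^2 .
\]
This proves the claim.

\paragraph{Spread vectors rarely refocus.}
Let $\mathcal A$ be the event that the pairs used at times $T_1+1,\dots,2T_1$ form a connected graph on $[n]$. A union bound over cuts gives $\PP(\mathcal A^c)\le\sum_{k\ge1}(ne^{-T_1/n})^k\le\frac12e^{-L^2}$.

Fix unit vectors $x,y$. Let $t$ be the first time at which $P_tx$ is spread, and suppose that $t\le T_1$. Write $P_tx=x'+x''$, where $\|x'\|_\infty\le h\sqrt{2/n}$ and $|x''|\le\delta/4$. Condition on the steps up to this stopping time and on all the later pairs, and let $P'=P_{2T_1}P_t^{-1}$.

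Adding $\pi$ to one of the later angles multiplies that rotation by the matrix that flips the signs of its two coordinates. Commuting this matrix to the right end of $P'$ only changes the signs of some other angles. So the law of $P'$ is invariant under right multiplication by each such flip. On $\mathcal A$, these flips generate all diagonal sign matrices of determinant one. Conditioning independent signs on their product costs a factor of at most $2$, so Hoeffding's inequality gives
\[
\PP\big(t\le T_1,\ \mathcal A,\ |\ip y{P'x'}|>\delta/4\big)\le4\exp\Big(-\frac{\delta^2n}{64h^2}\Big)\le4e^{-cn/L^2}.
\]
Let $s=\lfloor n/L^5\rfloor$, and take a $\frac14$-net of the unit sphere in each $s$-dimensional coordinate subspace. There are at most $(9n)^{2s}\le e^{2n/L^4}$ pairs of net points. By the claim and a union bound, with probability at least $1-2e^{-L^2}$ every such pair satisfies $|\ip y{P_{2T_1}x}|\le\delta/2$. The norm of a matrix is at most twice its maximum over a pair of $\frac14$-nets, and the lemma follows. \qed

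\end{document}
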